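\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\dt}{\partial_t}
\newcommand{\dz}{\partial_z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathfrak X}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[2]{\Vert #1\Vert_{#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Generic Non-existence of Sobolev Solutions to the Three-dimensional Inviscid Compressible and Incompressible Primitive Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free boundary problem for the three-dimensional inviscid compressible primitive equations that was formulated by Liu and Titi. For every integer $s\geq 20$, generic initial data in $H^s$ admit no $H^s$ solution on any time interval, and not even an $H^n$ solution with $n\geq \frac34 s+5$. The same holds for the incompressible inviscid primitive equations, with or without rotation. Hence no open condition on the data can play, in three dimensions, the role that the local Rayleigh condition plays in two. The cause is an instability whose rate is the cube root of the wave number. It occurs for an open and dense set of data, including data whose vertical profiles are spectrally stable in every direction. It also rules out Lipschitz dependence on the data, with any finite loss of derivatives.
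\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The inviscid primitive equations}

The atmosphere is a thin layer, and its large-scale motion is modeled by the primitive equations, in which the balance of vertical momentum is reduced to the hydrostatic relation (see, e.g., \cite{LTW}). For an isentropic gas under gravity, this relation forces the density to vanish at a finite height. Liu and Titi \cite[Section 4]{LT} therefore proposed the following free boundary problem, and left its analysis open:
\begin{equation}\label{FB}
\begin{cases}
\dt\varrho+\dv(\varrho v)+\partial_{3}(\varrho v_3)=0 & \text{in } \Omega(t),\\
\varrho(\dt v+v\cdot\nabla v+v_3\partial_3 v+fv^\perp)+\nabla \varrho^\gamma=0 & \text{in } \Omega(t),\\
\partial_3\varrho^\gamma+g\varrho=0 & \text{in } \Omega(t).
\end{cases}
\end{equation}
Here $\gamma>1$ and $\Omega(t)=\{x\in\T^2,\ 0<x_3<Z(t,x)\}$. The operators $\nabla,\dv,\Delta$ always act in the horizontal variable $x$. The horizontal velocity is $v=(v_1,v_2)$, and $v^\perp=(-v_2,v_1)$. The ground is impermeable, and the surface $x_3=Z$ moves with the gas and carries the condition $\varrho=0$. We have included a Coriolis parameter $f\in\R$, which is zero in \cite{LT}.

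With viscosity, the theory of the primitive equations is well developed. Cao and Titi \cite{CT} prove global well-posedness in the incompressible case. In the compressible case, local strong solutions are constructed in \cite{LT}, and global ones for small data in \cite{HIRZ}. Large two-dimensional strong solutions and three-dimensional weak solutions are the subject of the recent preprints \cite{P1,P2}. Viscous versions of \eqref{FB} are solved by Liu, Titi and Xin \cite{LTX} and by Z\"ochling \cite{Zo}.

Without viscosity, the vertical velocity has one horizontal derivative less than $v$, and most results concern incompressible flows. Analytic data give rise to local solutions \cite{KTVZ,GILT}. Weak solutions, compressible ones included, are obtained by convex integration in \cite{BMT}. In Sobolev spaces, Renardy \cite{Re} and Han-Kwan and Nguyen \cite{HN} show ill-posedness near shear flows that have an unstable normal mode; see \cite{ILT,BCE} for rotating and stratified flows. On the other hand, the \emph{two-dimensional} equations are well-posed under the local Rayleigh condition $\partial_3^2v_1\neq0$, by the work of Brenier \cite{Br} and of Masmoudi and Wong \cite{MW}; see also \cite{Gr,KMVW}. These results suggest that well-posedness is decided by the spectral stability of the vertical profiles, as it is for the related Vlasov--Benney equation \cite{HR}. In three dimensions, to our knowledge, an open set of Sobolev data on which the equations are well-posed has been neither found nor excluded.

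In this work we show that there is no such set, either for \eqref{FB} or for the incompressible equations. The instability responsible for this is not a normal mode of any vertical profile. It is produced by the turning of the vertical shear relative to the wave vector, and it is present for an open and dense set of data.

Section \ref{sec:main} contains a common formulation of the models and the main theorems. In section \ref{sec:adjoint} we construct approximate solutions of an associated adjoint problem, which detect the instability. In section \ref{sec:nonlinear} we test the nonlinear equations with them and prove the main theorems. Section \ref{sec:limit} gives a consequence for the hydrostatic limit.

\subsection{Reformulation, analysis and main theorems}\label{sec:main}

Let $\Omega=\T^2\times(0,1)$ and $\alpha\geq0$, and write
\[
d\mu=(\alpha+1)z^\alpha\,dz,\qquad \overline v=\int_0^1v\,d\mu,\qquad \widetilde v=v-\overline v .
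\]
We consider the following system for $\rho(t,x)>0$ and $v(t,x,z)$:
\begin{equation}\label{PE}
\begin{cases}
\dt\rho+\dv(\rho\overline v)=0,\\
\dt v+v\cdot\nabla v+w\dz v+fv^\perp+\nabla\Phi=0,\\
\rho w=-z^{-\alpha}\displaystyle\int_0^z y^\alpha\dv(\rho\widetilde v)(t,x,y)\,dy .
\end{cases}
\end{equation}
The first and third equations say that $w=0$ at $z=0,1$ and
\begin{equation}\label{cont}
\dt\rho+\dv(\rho v)+z^{-\alpha}\dz(z^\alpha\rho w)=0 .
\end{equation}
The potential $\Phi(t,x)$ is determined in one of two ways.

\subsubsection*{The compressible case}
Here $\Phi=H(\rho)$, where $H\in C^\infty(0,\infty)$ and $H'>0$. This case contains \eqref{FB}. Indeed, the hydrostatic relation gives $\varrho^{\gamma-1}=\frac{\gamma-1}{\gamma}g(Z-x_3)$, so $\nabla\varrho^\gamma=\varrho g\nabla Z$. As in \cite{LT}, let $z=1-x_3/Z$, and let $w$ be the material derivative of $z$. The mass element is a constant multiple of $Z^{\alpha+1}z^\alpha\,dx\,dz$ with $\alpha=1/(\gamma-1)$. Thus \eqref{FB} becomes \eqref{PE} with
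\[
\rho=Z^{\alpha+1},\qquad H(\rho)=g\rho^{1/(\alpha+1)} .
\]
With $\alpha=0$ and $H=\frac{\gamma}{\gamma-1}\rho^{\gamma-1}$ one obtains the inviscid compressible primitive equations without gravity. With $\alpha=0$ and $H=g\rho$ one obtains Benney's long wave equations \cite{Be} in two horizontal dimensions.

\subsubsection*{The incompressible case}
Here $\alpha=0$, $\rho\equiv1$ and $\dv\overline v=0$. The potential is the pressure, given by
\begin{equation}\label{pressure}
-\Delta\Phi=\dv\dv\overline{v\otimes v}+f\dv\overline v^\perp,\qquad \int_{\T^2}\Phi\,dx=0 .
\end{equation}
These are the inviscid primitive equations, also called the hydrostatic Euler equations.

\subsubsection*{Main theorems}
In both cases we set $u=(\rho,v)$ and write \eqref{PE} as $\dt u=F(u)$. For an integer $s\geq2$, let $\X^s$ be the set of $u\in H^s(\T^2)\times H^s(\Omega)$ with $\rho>0$ in the compressible case, and with $\rho=1$, $\dv\overline v=0$ in the incompressible case. Let $\X^\infty=\bigcap_s\X^s$. For $n\geq5$, an \emph{$H^n$ solution} on $[0,T]$ is a function $u\in L^\infty(0,T;H^n)$ with values in $\X^n$ such that $\inf\rho>0$ and $u(t)=u_0+\int_0^tF(u)\,dt'$.

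Recall that a set is meagre if it is a countable union of nowhere dense sets. By Baire's theorem, the complement of a meagre subset of $\X^s$ is dense.

\begin{theorem}\label{thm:1}
Consider either case, with any $f\in\R$. Let $s$ and $n$ be integers with $\frac34s+5\leq n\leq s$. Then the set of $u_0\in\X^s$ for which \eqref{PE} has an $H^n$ solution on $[0,T]$, for some $T>0$, is meagre in $\X^s$.
\end{theorem}

In particular, for $s\geq20$, every non-empty open subset of $\X^s$ contains data that have no $H^s$ solution. Uniqueness and continuous dependence play no part in this statement.

The second theorem allows an arbitrary loss of derivatives, and it identifies the unstable data. We say that $u_0$ satisfies \emph{condition} (G) if there are $x_0\in\T^2$, $z_0\in(0,1)$ and a unit vector $k\in\R^2$ such that $k\cdot v_0(x_0,\cdot)$ attains its minimum over $[0,1]$ only at $z_0$, and
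\begin{equation}\label{G}
a:=k\cdot\dz^2v_0>0,\qquad b:=k\cdot\bigl(2(\dz v_0\cdot\nabla)v_0+f\dz v_0^\perp\bigr)\neq0\qquad\text{at }(x_0,z_0).
\end{equation}
This condition is open and dense (Lemma \ref{lem:dense}, below). Let $\mathfrak Y$ be the Fr\'echet space of smooth perturbations: all smooth pairs $(\rho,v)$ in the compressible case, and those with $\rho=0$, $\dv\overline v=0$ in the incompressible case.

\begin{theorem}\label{thm:2}
Let $u$ be a $C^\infty$ solution of \eqref{PE} on $[0,T]\times\overline\Omega$ whose initial value $u_0$ satisfies {\rm(G)}.
\begin{enumerate}
\item[\rm(a)] The set of initial data in $\mathfrak Y$ for which the linearized equation $\dt d=F'(u)d$ has a solution in $L^\infty(0,T';H^5)$, for some $T'>0$, is meagre in $\mathfrak Y$.
\item[\rm(b)] For every integer $s\geq2$ and every $\theta\in(\frac12,1]$, there are data $u_0^\eps\in\X^\infty\setminus\{u_0\}$, converging to $u_0$ in $H^s$ as $\eps\to0$, with the following property. If, along a sequence $\eps\to0$, they have $H^5$ solutions $u^\eps$ on $[0,T]$, then along this sequence
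\[
\frac{\norm{u^\eps-u}{L^\infty(0,T;H^2)}}{\norm{u^\eps_0-u_0}{H^s}^\theta}\longrightarrow\infty .
\]
\end{enumerate}
\end{theorem}

For example, in the incompressible case let
\[
v_0=\bigl(z-\tfrac12,\ (z-\tfrac12)^2+\sin2\pi x_1\bigr).
\]
At every $x$ and in every direction, the profile is a polynomial of degree at most two, so it has no unstable mode by Rayleigh's criterion. Nevertheless, (G) holds with $k=(0,1)$, $z_0=\frac12$ and $b=4\pi\cos2\pi x_1+f$.

We make no claim about the existence of nonlinear solutions with less regularity than in Theorem \ref{thm:1}, about exponents $\theta\leq\frac12$, or about Gevrey classes.

\subsubsection*{The mechanism}
The following description is heuristic and is not used in the proofs. A wave of $\Phi$ with a large wave vector $\lambda k$ interacts most strongly with the level at which $k\cdot v$ is extremal. In a two-dimensional flow this is a level of zero vorticity, and it moves with the fluid. In three dimensions it is only the level at which the shear is orthogonal to the wave vector. Both vectors turn, so this level drifts through the fluid with speed $|b|/a$.

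A fluid layer that is passed in this way resonates with the wave twice. The disturbance it receives the first time is sheared out, is restored after $k\cdot\dz v$ changes sign, and is returned to the wave the second time. On the time scale $\lambda^{-1/3}$, this feedback leads to the dispersion relation
\begin{equation}\label{E}
E(p):=\int_0^\infty R^{1/2}e^{iR^3-pR}\,dR=0 .
\end{equation}
We will show that $E$ has a zero $p_0$ with $\operatorname{Re}p_0>0$. The corresponding growth rate is $(\lambda b^2/24a)^{1/3}\operatorname{Re}p_0$. When $b=0$ the cubic phase is absent, and the integral equals $\Gamma(\frac32)p^{-3/2}$, which has no zeros.

Several ingredients have antecedents. The kinetic form of the equations is due to Zakharov \cite{Za}; see also \cite{Br,HN}. The restoration of a sheared disturbance is Orr's mechanism \cite{Orr}. In plasma physics, related effects are the echo \cite{GOM} and the instability of ring distributions in a magnetic field \cite{DGH}. For the Prandtl equations, G\'erard-Varet and Dormy \cite{GD} find a viscous instability at a critical point of the profile, and Liu, Wang and Yang \cite{LWY} observe that in three dimensions such a point can be produced by the choice of the direction $k$. The use of adjoint asymptotic solutions and of Baire's theorem to disprove solvability goes back to Lewy and H\"ormander \cite{Le,Ho60}. For non-existence results for nonlinear systems that are not hyperbolic, see M\'etivier \cite{Me}.

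\subsection{Preliminaries}

We write $\norm{\cdot}{j}$ for the $H^j$ norm. The notation $A\lesssim B$ means $A\leq CB$ with $C$ independent of the small parameter $\eps$, and $c$ denotes a positive constant independent of $\eps$. A quantity is $O(t^\infty)$ if it is $O(t^N)$ for every $N$. A \emph{formal solution} is a function $u\in C^\infty([0,T];\X^\infty)$ such that $\dt u-F(u)=O(t^\infty)$ in every $H^j$.

\begin{lemma}\label{lem:F}
For $j\geq2$, the maps $F:\X^{j+1}\to H^j$ and $\Phi:\X^j\to H^j(\T^2)$ are smooth. They are Lipschitz on sets where the norm of $u$ and $1/\rho$ are bounded. Every $u_0\in\X^\infty$ is the initial value of a formal solution.
\end{lemma}
\begin{proof}
We have $\rho w=-z\int_0^1y^\alpha\dv(\rho\widetilde v)(x,yz)\,dy$. The dilation $z\mapsto yz$ acts on $H^j(\Omega)$ with norm at most $y^{-1/2}$, which is integrable. The mapping properties follow, since $H^j(\Omega)$ is an algebra for $j\geq2$. In the incompressible case, \eqref{pressure} shows that the values of $F$ satisfy the linear constraints that define $\mathfrak Y$. The equation therefore determines all the derivatives $\dt^ju(0)\in\mathfrak Y$, $j\geq1$, recursively. Borel's lemma gives a smooth function with this Taylor series, and it takes values in $\X^\infty$ for small $t$.
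\end{proof}

\begin{lemma}\label{lem:dense}
For $s\geq4$, the data that satisfy {\rm(G)} form an open subset of $\X^s$, and the smooth data that satisfy {\rm(G)} are dense in $\X^s$.
\end{lemma}
\begin{proof}
Openness follows from $H^4(\Omega)\subset C^2(\overline\Omega)$. For density, we start from a smooth datum, fix $x_0$, and make several arbitrarily small changes of $v_0$, none of which affects $\dv\overline{v_0}$.

After adding a function of $z$, we may assume that the three points $v_0(x_0,z)$, $z=0,\frac12,1$, are not collinear. Then there is a unit vector $k$ with
\[
k\cdot v_0(x_0,\tfrac12)<k\cdot v_0(x_0,0)=k\cdot v_0(x_0,1).
\]
Let $z_0\in(0,1)$ be a minimum point of $k\cdot v_0(x_0,\cdot)$. Adding a small positive multiple of $(z-z_0)^2k$ makes it the only one and gives $a>0$. Adding a small multiple of $(z-z_0)k^\perp$ makes $\dz v_0(x_0,z_0)$ a non-zero multiple of $k^\perp$. Finally, let $\sigma\in C^\infty(\T^2)$ be equal to $(k^\perp\cdot(x-x_0))^2$ near $x_0$. The field $W=(\nabla\sigma)^\perp$ is divergence free and vanishes at $x_0$, and $k\cdot(k^\perp\cdot\nabla)W(x_0)=-2$. Adding a small multiple of $W$ gives $b\neq0$.
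\end{proof}

Let $\mathcal S$ be the space of smooth functions on $[0,\infty)\times\R$ that decrease rapidly together with all their derivatives.

\begin{lemma}\label{lem:osc}
For $B\in\mathcal S$ and $0<\eps\leq1$, let
\[
I_\eps[B]=\int_0^\infty\!\!\int_\R e^{iRq^2/\eps^2}B(R,q)\,dq\,dR .
\]
There are continuous linear functionals $\ell_j$ on $\mathcal S$ such that, for every $N$, the difference $I_\eps[B]-\sum_{1\leq j<N}\eps^j\ell_j(B)$ is bounded by $\eps^N$ times a continuous seminorm of $B$. Moreover,
\[
\ell_1(B)=\sqrt\pi\,e^{i\pi/4}\int_0^\infty R^{-1/2}B(R,0)\,dR .
\]
\end{lemma}
\begin{proof}
Only the part of $B$ that is even in $q$ contributes. We write it as $B(R,0)e^{-q^2}+q^2B_1(R,q)$, where $B\mapsto B_1$ is continuous on $\mathcal S$. Evaluating the Gaussian integral in the first term, and integrating by parts in $R$ in the second, we find
\begin{equation}\label{rec}
I_\eps[B]=\sqrt\pi\,\eps\int_0^\infty\frac{B(R,0)}{(\eps^2-iR)^{1/2}}\,dR+i\eps^2\int_\R B_1(0,q)\,dq+i\eps^2I_\eps[\partial_RB_1].
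\end{equation}
In the first integral we integrate by parts $N$ times. The boundary terms are constant multiples of $\eps^{2j+1}\partial_R^jB(0,0)$, $j<N$. The remaining term is a constant multiple of $\int_0^\infty\partial_R^NB(R,0)(\eps^2-iR)^{N-1/2}dR$, which is a $C^{N-1}$ function of $\eps^2\in[0,1]$. Since $N$ is arbitrary, the first integral has a complete expansion in powers of $\eps$, with coefficients and remainders controlled by seminorms of $B$. We conclude by iterating \eqref{rec} and using $|I_\eps[B]|\leq\norm{B}{L^1}$.
\end{proof}

\section{The associated adjoint problem}\label{sec:adjoint}

Throughout this section, $u=(\rho,v)$ is a formal solution on $[0,T]$, with vertical velocity $w$ and potential $\Phi$. We set $\beta=1/H'(\rho)$ in the compressible case and $\beta=0$ in the incompressible case.

\subsection{A duality identity}

Let $X(t';t,x,\xi)$ be the position at time $t'$ of the particle that obeys
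\begin{equation}\label{newton}
\ddot X+f\dot X^\perp+\nabla\Phi(t',X)=0,\qquad (X,\dot X)|_{t'=t}=(x,\xi).
\end{equation}
Given a smooth complex function $G(t,x)$ that vanishes for $t$ near $T$, define
\begin{equation}\label{psi}
\begin{aligned}
\psi(t,x,\xi)&=\int_t^TG\bigl(t',X(t';t,x,\xi)\bigr)\,dt',\\
\K G(t,x)&=\dv\int_0^1\rho(t,x)\,(\nabla_\xi\psi)\bigl(t,x,v(t,x,z)\bigr)\,d\mu .
\end{aligned}
\end{equation}
Then
\begin{equation}\label{vlasov}
\dt\psi+\xi\cdot\nabla\psi-(\nabla\Phi+f\xi^\perp)\cdot\nabla_\xi\psi=-G .
\end{equation}
We abbreviate $\psi(t,x,v(t,x,z))$ to $\psi[v]$, and likewise for the derivatives of $\psi$. The notation $\psi[v_0]$ refers to $t=0$. The symbol $\iint$ denotes the integral over $(0,T)\times\Omega$ with respect to $dt\,dx\,d\mu$.

Let $\hat u=(\hat\rho,\hat v)\in L^\infty(0,T;H^5)\cap W^{1,\infty}(0,T;H^4)$ be a second function with values in $\X^5$ and $\inf\hat\rho>0$, and let $\hat\Phi$ be its potential. If $(r_1,r_2)=\dt\hat u-F(\hat u)$, we put
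\[
\mathcal R(\hat u)=\iint\bigl(r_1\psi[\hat v]+\hat\rho\,r_2\cdot\nabla_\xi\psi[\hat v]\bigr).
\]
This quantity vanishes if $\hat u$ is a solution.

\begin{lemma}\label{lem:dual}
Let $\varphi=\hat\Phi-\Phi$. Then
\begin{equation}\label{dual}
\int_\Omega\bigl(\hat\rho_0\psi[\hat v_0]-\rho_0\psi[v_0]\bigr)\,dx\,d\mu=\iint\varphi\,(\beta G-\K G)+\mathcal Q+\mathcal R(u)-\mathcal R(\hat u),
\end{equation}
where
\begin{equation}\label{Q}
\mathcal Q=\iint(\hat\rho-\rho-\beta\varphi)\,G+\iint\nabla\varphi\cdot\bigl(\hat\rho\,\nabla_\xi\psi[\hat v]-\rho\,\nabla_\xi\psi[v]\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Differentiate $\int_\Omega\hat\rho\,\psi[\hat v]\,dx\,d\mu$ in time, and use \eqref{cont} and the momentum equation, with their residuals $r_1$ and $r_2$. There are no boundary terms, because the vertical velocity vanishes at $z=0,1$. By \eqref{vlasov}, and since $\psi=0$ at $t=T$, we obtain
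\[
\int_\Omega\hat\rho_0\psi[\hat v_0]\,dx\,d\mu=\iint\hat\rho\,\bigl(G+\nabla\varphi\cdot\nabla_\xi\psi[\hat v]\bigr)-\mathcal R(\hat u).
\]
Subtract the same identity for $u$, in which $\varphi$ is replaced by zero, and note that $\iint\rho\nabla\varphi\cdot\nabla_\xi\psi[v]=-\iint\varphi\,\K G$.
\end{proof}

The term $\mathcal Q$ is quadratic in $\hat u-u$. A solution of the adjoint problem $\beta G=\K G$ that vanishes near $t=T$ therefore imposes a constraint on the initial perturbation. The rest of this section proves the following proposition, which provides such solutions up to an arbitrarily small error, at the wave number $\eps^{-3}$.

\begin{proposition}\label{prop:quasi}
Suppose that $u_0$ satisfies {\rm(G)}, and let $M\in\mathbb N$. For small $\eps>0$, there are a smooth function $G=G_\eps$, vanishing for $t$ near $T$, and a smooth real vector field $P_\eps$ on $\overline\Omega$ with the following properties. First,
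\begin{equation}\label{q1}
\norm{\beta G-\K G}{L^\infty((0,T)\times\T^2)}\lesssim\eps^M .
\end{equation}
Second, for every multi-index $\nu$, uniformly for $\xi$ in bounded sets,
\begin{equation}\label{q2}
|G|+\eps^{3|\nu|}|\partial_\xi^\nu\psi|\lesssim e^{-ct/\eps}.
\end{equation}
Third, for every $\nu$, $j\geq0$ and $W\in H^j(\Omega)$, uniformly in $t$,
\begin{equation}\label{q3}
\Bigl|\int_\Omega WG\,dx\,d\mu\Bigr|+\eps^{3|\nu|}\Bigl|\int_\Omega W\,\partial^\nu_\xi\psi[v]\,dx\,d\mu\Bigr|\lesssim\eps^{3j}\norm{W}{j}.
\end{equation}
Finally, $\overline{P_\eps}=0$, $|P_\eps|\lesssim1$, $\norm{P_\eps}{j}\lesssim\eps^{-3j}$ for every $j$, and
\begin{equation}\label{q4}
\Bigl|\int_\Omega\rho_0P_\eps\cdot\nabla_\xi\psi[v_0]\,dx\,d\mu\Bigr|\geq c\,\eps^3 .
\end{equation}
\end{proposition}

\subsection{The dispersion relation}

\begin{lemma}\label{lem:zero}
The function $E$ in \eqref{E} is holomorphic in $\{\operatorname{Re}p>0\}$ and does not vanish identically. It has a zero $p_0$ in this half-plane.
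\end{lemma}
\begin{proof}
Holomorphy is clear. Let $\zeta$ range over a compact subset of $\mathbb C$, let $\Lambda\in\pi\mathbb N$ be large, and set
\[
p_\Lambda(\zeta)=3i\Lambda^{2/3}+\Lambda^{-1/3}(\log\Lambda+\zeta).
\]
This number has positive real part. The substitution $R=\Lambda^{1/3}y$ gives
\[
E(p_\Lambda(\zeta))=\Lambda^{1/2}\int_0^\infty y^{1/2}e^{i\Lambda(y^3-3y)}\,\omega(y)\,dy,\qquad \omega(y)=e^{-(\log\Lambda+\zeta)y},
\]
and $|\omega^{(j)}(y)|\leq C_j(\log\Lambda)^je^{-y}$. Using a fixed partition of unity, we split the integral into a part near $y=1$, a part near $y=0$, and the rest. Below, $\mathcal O$ stands for a quantity that is $O(\Lambda^{-2}(\log\Lambda)^C)$.

On the support of the rest, the phase has no critical point. Two integrations by parts show that this part is $\mathcal O$.

At $y=1$ the phase has a critical point, with value $-2$ and second derivative $6$. We apply the stationary phase formula with two terms \cite[Theorem 7.7.5]{Ho}. Its remainder is bounded by $C\Lambda^{-2}$ times the $C^4$ norm of the amplitude. Since $\omega^{(j)}(1)=O(\Lambda^{-1}(\log\Lambda)^j)$, the second term is also $\mathcal O$. As $e^{-2i\Lambda}=1$, this part equals
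\[
\sqrt{\pi/3}\;e^{i\pi/4}e^{-\zeta}\Lambda^{-3/2}+\mathcal O .
\]

Near $y=0$ we substitute $\eta=3y-y^3$, and obtain $\int_0^\infty\eta^{1/2}e^{-i\Lambda\eta}\omega_1(\eta)\,d\eta$, where $\omega_1$ is smooth, has bounded support, and $\omega_1(0)=3^{-3/2}$. Write $\omega_1=3^{-3/2}e^{-\eta}+\eta\,\omega_2(\eta)$. The second term contributes $\mathcal O$, after two integrations by parts. The first term contributes
\[
3^{-3/2}\,\Gamma(\tfrac32)(1+i\Lambda)^{-3/2}=-\tfrac16\sqrt{\pi/3}\;e^{i\pi/4}\Lambda^{-3/2}+\mathcal O .
\]
Consequently, as $\Lambda\to\infty$,
\[
\Lambda E(p_\Lambda(\zeta))\longrightarrow\sqrt{\pi/3}\;e^{i\pi/4}\bigl(e^{-\zeta}-\tfrac16\bigr)
\]
locally uniformly in $\zeta$. By Hurwitz's theorem, for large $\Lambda$ the left-hand side has a zero near $\zeta=\log6$.
\end{proof}

\subsection{The phase}\label{sec:phase}

Let $x_0,z_0,k$ be as in (G). We denote by $O_j$ the open ball of radius $jr_0$ about $x_0$. In this subsection, $r_0$ and then a time $T_1\in(0,T)$ are taken sufficiently small.

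Extend $v$ smoothly to small negative times. For $(t,x,\eta)$ near $(0,x_0,k)$, the function $\eta\cdot v(t,x,\cdot)$ has a unique minimum point in $[0,1]$, which is interior and non-degenerate. The minimum is therefore a smooth function of $(t,x,\eta)$. The method of characteristics gives a smooth real solution on $[0,T_1]\times\overline{O_3}$ of
\[
\dt S+\min_{z\in[0,1]}v(t,x,z)\cdot\nabla S=0,\qquad S(0,x)=k\cdot(x-x_0).
\]
The function
\[
U(t,x,z)=\dt S+v\cdot\nabla S
\]
is non-negative. It vanishes exactly on a smooth graph $z=z_*(t,x)$, with $z_*(0,x_0)=z_0$. Let $a(x)>0$ and $b(x)\neq0$ be the expressions in \eqref{G}, evaluated at $(x,z_*(0,x))$, and put
\[
m(x)=\frac{b(x)^2}{24\,a(x)}>0 .
\]

For $t,r\geq0$ with $t+r\leq T_1$, let
\[
Y(t,r,x,z)=X\bigl(t+r;t,x,v(t,x,z)\bigr)=x+O(r).
\]
If $T_1$ is small, then $Y\in O_1$ implies $x\in O_2$, and $x\in O_2$ implies $Y\in O_3$ and
\begin{equation}\label{nonstat}
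\bigl|\nabla_x[S(t+r,Y)]\bigr|\geq\tfrac12 .
\end{equation}
For $x\in O_2$, define a smooth function $\Psi$ by
\[
S(t+r,Y)-S(t,x)=r\,\Psi(t,r,x,z).
\]
Then $\Psi=U$ at $r=0$.

Since $U(0,x_0,\cdot)^{-2}$ is not constant, there is a real $h\in C_c^\infty((0,1)\setminus\{z_0\})$ such that
\begin{equation}\label{h}
\int_0^1h\,d\mu=0,\qquad \int_0^1\frac{h(z)}{U(0,x,z)^2}\,d\mu>0
\end{equation}
at $x=x_0$, and hence for all $x\in O_3$ if $r_0$ is small.

By the Morse lemma with parameters, there is an open interval $I\Subset(0,1)$ containing $z_0$, which we take disjoint from $\operatorname{supp}h$, such that
\begin{equation}\label{morse}
\Psi(t,r,x,z)=\Psi_*(t,r,x)+q(t,r,x,z)^2\qquad\text{for }z\in I .
\end{equation}
Here $\Psi_*$ and $q$ are smooth, $\dz q>0$, and $q(t,r,x,\cdot)$ vanishes at a point close to $z_0$. Fix $\kappa\in C_c^\infty(I)$ equal to one near $z_0$. After decreasing $r_0$ and $T_1$ once more, we have $\kappa=1$ where $q=0$, and
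\begin{equation}\label{nonres}
\partial_r(r\Psi)\geq c>0\qquad\text{for }z\in\operatorname{supp}(1-\kappa).
\end{equation}

\begin{lemma}\label{lem:phase}
We have $\Psi_*(t,r,x)=m(x)r^2+O((t+r)^3)$.
\end{lemma}
\begin{proof}
Let $D=\dt+v\cdot\nabla+w\dz$. We first compute $D\dz U$ at the point $(0,x,z_*(0,x))$. The momentum equation holds at $t=0$, and gives
\[
D\dz v=-(\dz v\cdot\nabla)v-\dz w\,\dz v-f\dz v^\perp .
\]
Moreover, $D\partial_{x_i}S=\partial_{x_i}U-\partial_{x_i}v\cdot\nabla S$. At the point considered, $\nabla S=k$. Also $\nabla U=0$ and $k\cdot\dz v=0$ there, because $U(0,\cdot,\cdot)$ has a minimum. Since $\dz U=\dz v\cdot\nabla S$, it follows that
\[
D\dz U=-k\cdot\bigl(2(\dz v\cdot\nabla)v+f\dz v^\perp\bigr)=-b .
\]
Let $\zeta=z-z_*(t,x)$. Near this point, $U$ is the product of $\zeta^2/2$ and a smooth function whose value at the point is $a$. Hence $D\zeta=-b/a$ there.

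Let $\Gamma(r)$ be the integral curve of $D$ with $\Gamma(0)=(t,x,z)$. By the above,
\[
U(\Gamma(r))=\frac a2\Bigl(\zeta-\frac{br}{a}\Bigr)^2+O\bigl((t+r+|\zeta|)^3\bigr).
\]
Since $u$ is a formal solution, the horizontal component of $\Gamma$ solves \eqref{newton} with $\xi=v(t,x,z)$, up to a force that is $O((t+r)^\infty)$. It therefore differs from $Y$ by $O(r^2(t+r)^\infty)$. As $DS=U$, we conclude that, up to $O((t+r+|\zeta|)^3)$,
\[
\Psi=\frac1r\int_0^rU(\Gamma(r'))\,dr'=\frac a2\zeta^2-\frac b2\zeta r+\frac{b^2r^2}{6a}=\frac a2\Bigl(\zeta-\frac{br}{2a}\Bigr)^2+\frac{b^2r^2}{24a}.
\]
At the critical point of $\Psi$ in $I$ we have $\zeta=br/(2a)+O((t+r)^2)$, and the lemma follows.
\end{proof}

\subsection{Construction of the approximate solutions}

Let $p(x)=m(x)^{1/3}p_0$, with $p_0$ from Lemma \ref{lem:zero}. Then $\operatorname{Re}p\geq c>0$. Let $\A$ be the space of finite sums
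\[
A(\tau,x)=e^{-p(x)\tau}\sum_j a_j(x)\tau^j,\qquad \tau\geq0,\quad a_j\in C_c^\infty(O_1).
\]
It is invariant under $\partial_\tau$ and $\nabla$. Fix $\chi\in C_c^\infty([0,T_1))$ equal to one near zero, and set
\[
G_A(t,x)=\chi(t)\,e^{iS(t,x)/\eps^3}A(t/\eps,x).
\]
Both $G_A$ and $\K G_A$ vanish outside $[0,T_1)\times O_2$.

\begin{lemma}\label{lem:exp}
There are linear maps $L_j:\A\to\A$ such that, for every $A\in\A$ and every $N$,
\begin{equation}\label{exp}
(\beta-\K)G_A=\eps^{-3}e^{iS/\eps^3}\sum_{j<N}\eps^j(L_jA)(t/\eps,x)+O(\eps^{N-3})
\end{equation}
uniformly on $[0,T_1]\times O_2$. The first of them is
\begin{equation}\label{L0}
(L_0A)(\tau,x)=C_0(x)\int_0^\infty R^{1/2}e^{im(x)R^3}A(\tau+R,x)\,dR,
\end{equation}
where $C_0$ is smooth and nowhere zero.
\end{lemma}
\begin{proof}
By \eqref{newton}, $\partial_\xi X(t+r;t,x,\xi)$ is $r$ times a smooth matrix that equals the identity at $r=0$. Also $\partial_xY$ is the identity at $r=0$. Hence \eqref{psi} gives
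\[
\K G_A=\int_0^1\!\!\int_0^\infty r\sum_{|\nu|\leq2}b_\nu(t,r,x,z)\,(\partial_x^\nu G_A)(t+r,Y)\,dr\,d\mu,
\]
with smooth coefficients $b_\nu$, and at $r=0$ the terms of second order add up to $\rho\Delta G_A$. We substitute $t=\eps\tau$ and $r=\eps R$, and obtain
\begin{equation}\label{KG}
e^{-iS/\eps^3}\K G_A=\eps^{-4}\int_0^1\!\!\int_0^\infty R\,e^{iR\Psi(\eps\tau,\eps R,x,z)/\eps^2}B\,dR\,d\mu,
\end{equation}
where
\[
B=\chi(\eps\tau+\eps R)\sum_{|\nu|\leq2}c_\nu(\eps\tau,\eps R,x,z,\eps)\,(\partial^\nu_xA)\bigl(\tau+R,Y(\eps\tau,\eps R,x,z)\bigr).
\]
The coefficients $c_\nu$ are smooth, and they are polynomials in their last argument. Since $|k|=1$,
\begin{equation}\label{B0}
B|_{\eps=0}=-\rho_0(x)A(\tau+R,x).
\end{equation}

Call a function of $(\tau,R,x,z,\eps)$, with $\tau,R\geq0$ and $0\leq\eps\leq1$, \emph{admissible} if it has the following two properties.
\begin{itemize}
\item It is smooth, it vanishes for $\eps(\tau+R)\geq T_1$, and each of its derivatives is $O(e^{-c(\tau+R)})$.
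\item Each of its Taylor coefficients in $\eps$ at $\eps=0$ is $e^{-p(x)\tau}$ times a polynomial in $\tau$, whose coefficients vanish for $x$ outside a compact subset of $O_1$.
\end{itemize}
The function $B$ is admissible, because $Y=x$ at $\eps=0$ and differentiation produces only powers of $\tau$ and $R$. Admissibility is preserved by $\partial_R$, by multiplication by $R$, and by multiplication by smooth functions of $(\eps\tau,\eps R,x,z)$. We split \eqref{KG} by means of $1=(1-\kappa)+\kappa$.

\medskip\noindent\textbf{The part away from the critical level.}
On the support of $1-\kappa$, the exponential in \eqref{KG} is reproduced by the operator
\begin{equation}\label{ibp}
\frac{\eps^2}{i\,[\partial_r(r\Psi)](\eps\tau,\eps R,x,z)}\,\partial_R ,
\end{equation}
whose denominator is bounded away from zero by \eqref{nonres}. Each integration by parts gains a factor $\eps^2$. It also produces a boundary term at $R=0$, where the exponential equals one. The first boundary term vanishes because of the factor $R$. We expand the other boundary terms in $\eps$ by Taylor's formula, and integrate in $z$. The result is a complete expansion in powers of $\eps$ with coefficients in $\A$, uniform in $\tau$ and $x$, which starts at order $\eps^0$. Taylor's formula gives an expansion of the same kind for $e^{-iS/\eps^3}\beta G_A$.

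\medskip\noindent\textbf{The part near the critical level.}
Here we take $q$ as the variable of integration. By \eqref{morse}, this part of \eqref{KG} equals $\eps^{-4}I_\eps[B^*]$, where
\[
B^*=R\,e^{iR\Psi_*(\eps\tau,\eps R,x)/\eps^2}\,B\,\kappa\,\frac{(\alpha+1)z^\alpha}{\dz q}
\]
is regarded as a function of $q$ instead of $z$. It is supported in a fixed bounded interval of $q$.

By Lemma \ref{lem:phase} and Taylor's formula, $\Psi_*(\eps\tau,\eps R,x)/\eps^2$ is a quadratic form in $(\tau,R)$ whose coefficients are smooth real functions of $(\eps\tau,\eps R,x)$. At $\eps=0$ it equals $m(x)R^2$, which does not depend on $\tau$. Therefore $B^*$ is admissible. In particular, it has a Taylor expansion in $\eps$ in the space $\mathcal S$ of functions of $(R,q)$, uniformly in $\tau$ and $x$. Applying Lemma \ref{lem:osc} to each term, we obtain a complete expansion of $\eps^{-4}I_\eps[B^*]$ with coefficients in $\A$. Its leading term is $\eps^{-3}\ell_1(B^*|_{\eps=0})$.

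At $\eps=0$ and $q=0$ we have $z=z_*(0,x)$ and $\dz q=\sqrt{a/2}$. Together with \eqref{B0}, this gives \eqref{L0} with
\[
C_0=e^{i\pi/4}\sqrt{2\pi/a}\;\rho_0\,(\alpha+1)\,z_*(0,x)^\alpha . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:onto}
The map $L_0:\A\to\A$ is onto, and $L_0(a_0e^{-p\tau})=0$ for every $a_0\in C_c^\infty(O_1)$.
\end{lemma}
\begin{proof}
The map $L_0$ commutes with multiplication by functions of $x$. Rescaling $R$ in \eqref{L0} gives
\[
L_0(\tau^je^{-p\tau})=C_0\,m^{-1/2}e^{-p\tau}\sum_{l=0}^j\binom jl\bigl(-m^{-1/3}\bigr)^lE^{(l)}(p_0)\,\tau^{j-l}.
\]
This vanishes for $j=0$. Let $l_0\geq1$ be the multiplicity of the zero $p_0$. Then $e^{p\tau}L_0(\tau^{j+l_0}e^{-p\tau})$ is a polynomial in $\tau$ of degree $j$, with smooth coefficients, whose leading coefficient vanishes nowhere. Surjectivity follows by induction on the degree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quasi}]
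Fix a non-negative $a_0\in C_c^\infty(O_1)$ that is not identically zero, and let $A_0=a_0e^{-p\tau}$. By Lemma \ref{lem:onto}, we can choose $A_1,A_2,\dots\in\A$ successively so that
\[
L_0A_j=-\sum_{l<j}L_{j-l}A_l .
\]
Set $G=\sum_{j<M+3}\eps^jG_{A_j}$. Then \eqref{q1} follows from \eqref{exp}.

We have $|\partial_x^\nu G|\lesssim\eps^{-3|\nu|}e^{-ct/\eps}$, which gives \eqref{q2}. More precisely,
\[
\eps^{3|\nu|}\partial^\nu_\xi\psi[v]=\int_0^{T_1-t}e^{iS(t+r,Y)/\eps^3}B_\nu\,dr\qquad\text{for }t\leq T_1,
\]
where $B_\nu$ is supported in $\{x\in O_2\}$ and is bounded together with all its $x$-derivatives, uniformly in $t,r,z$ and $\eps$. By \eqref{nonstat}, we may integrate by parts $j$ times in $x$, gaining $\eps^3$ each time. The same applies to $G$. This proves \eqref{q3}.

It remains to construct $P_\eps$. As in the derivation of \eqref{KG},
\[
\nabla_\xi\psi[v_0]=\eps^{-1}e^{iS(0,x)/\eps^3}\int_0^\infty R\,e^{iR\Psi(0,\eps R,x,z)/\eps^2}B'\,dR,
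\]
where $B'$ is an admissible vector function evaluated at $\tau=0$, and $B'=ia_0(x)k$ at $R=\eps=0$. For $z\in\operatorname{supp}h$ we have $\kappa=0$, and three integrations by parts with \eqref{ibp} give
\[
\nabla_\xi\psi[v_0]=-i\eps^3\,\frac{a_0(x)\,e^{iS(0,x)/\eps^3}}{U(0,x,z)^2}\,k+O(\eps^4).
\]
We define
\[
P_\eps(x,z)=a_0(x)\,h(z)\cos\bigl(k\cdot(x-x_0)/\eps^3\bigr)\,k .
\]
It satisfies the stated bounds, and $\overline{P_\eps}=0$ by \eqref{h}. By the Riemann--Lebesgue lemma,
\[
\eps^{-3}\int_\Omega\rho_0P_\eps\cdot\nabla_\xi\psi[v_0]\,dx\,d\mu\longrightarrow-\frac i2\int_{O_1}\rho_0a_0^2\int_0^1\frac{h(z)}{U(0,x,z)^2}\,d\mu\,dx .
\]
The limit is not zero by \eqref{h}. This proves \eqref{q4}.
\end{proof}

\section{Non-existence and dependence on the initial data}\label{sec:nonlinear}

Let $u$ be a formal solution on $[0,T]$ whose initial value satisfies (G). Let $K\geq10$ be an integer, and apply Proposition \ref{prop:quasi} with $M=K+4$. Consider the data
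\begin{equation}\label{data}
u_0^\eps=(\rho_0,\ v_0+\eps^KP_\eps)\in\X^\infty,\qquad \norm{u_0^\eps-u_0}{j}\lesssim\eps^{K-3j}.
\end{equation}
Suppose that, along a sequence $\eps\to0$, these data have $H^5$ solutions $\hat u=u^\eps$ on $[0,T]$ for which $\norm{\hat u}{L^\infty(0,T;H^2)}$ and $1/\hat\rho$ are uniformly bounded. We apply Lemma \ref{lem:dual}. By \eqref{q2} and \eqref{q4}, the left-hand side of \eqref{dual} has modulus at least $c\eps^{K+3}-C\eps^{2K-6}$. On the right-hand side, the first term is $O(\eps^{K+4})$ by \eqref{q1}, and $\mathcal R(\hat u)=0$. Moreover, $\mathcal R(u)=O(\eps^\infty)$ by \eqref{q2}, since the residual of $u$ is $O(t^\infty)$. Therefore
\begin{equation}\label{lower}
|\mathcal Q|\geq c\,\eps^{K+3}\qquad\text{for small }\eps .
\end{equation}
Both nonlinear results follow from upper bounds for $\mathcal Q$ that contradict \eqref{lower}.

\subsection{Failure of uniform bounds}

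For $N\in\mathbb N$, let $\mathcal E_N$ be the set of data in $\X^s$ that have an $H^n$ solution on $[0,1/N]$ with
\begin{equation}\label{EN}
\norm{u}{L^\infty(0,1/N;H^n)}\leq N,\qquad \rho\geq1/N .
\end{equation}

\begin{proposition}\label{prop:interior}
If $\frac34s+5\leq n\leq s$, then $\mathcal E_N$ is closed and has empty interior in $\X^s$.
\end{proposition}
\begin{proof}
Note that $n\geq20$. By Lemma \ref{lem:F}, the solutions that satisfy \eqref{EN} are uniformly Lipschitz in time with values in $H^{n-1}$. Any sequence of them therefore has a subsequence that converges in $C([0,1/N];H^{n-1})$. The limit is again a solution satisfying \eqref{EN}. Hence $\mathcal E_N$ is closed.

Suppose that $\mathcal E_N$ has an interior point. By Lemma \ref{lem:dense}, it has a smooth interior point $u_0$ that satisfies (G). Let $u$ be a formal solution with this initial value on an interval $[0,T]$, with $T\leq1/N$, and take $K=3s+1$. By \eqref{data}, $u_0^\eps\in\mathcal E_N$ for small $\eps$. Let $\hat u$ be any corresponding solution that satisfies \eqref{EN}, and let $d=\hat u-u$. Then \eqref{lower} holds.

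\medskip\noindent\textbf{Smallness of the difference for short times.}
Let $t_\eps=\eps^{1-1/n}$ and $D_j=\norm{d}{L^\infty(0,t_\eps;H^j)}$. We have $D_n\lesssim1$. For $3\leq j<n$, Lemma \ref{lem:F} and the integral form of the equations give
\[
D_j\lesssim\eps^{3(s-j)}+t_\eps D_{j+1}+t_\eps^n\lesssim t_\eps^{n-j}+t_\eps D_{j+1}.
\]
By downward induction, $D_3\lesssim t_\eps^{n-3}\leq\eps^{n-4}$. Using Lemma \ref{lem:F} for $\varphi=\hat\Phi-\Phi$, we obtain, for $t\leq t_\eps$,
\begin{equation}\label{small}
\norm{d}{L^\infty}+\norm{\nabla\varphi}{L^\infty}\lesssim\eps^{n-4},\qquad \norm{d}{n-1}+\norm{\nabla\varphi}{n-1}\lesssim1 .
\end{equation}
Consider a product of $j+1$ components of $(d,\nabla\varphi)$, multiplied by a function that is bounded in $H^{n-1}$. By \eqref{small} and Moser's product inequality, its $H^{n-1}$ norm is $O(\eps^{(n-4)j})$.

\medskip\noindent\textbf{Estimate of the quadratic term.}
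By \eqref{q2}, the times $t>t_\eps$ contribute $O(\eps^\infty)$ to \eqref{Q}. For $t\leq t_\eps$ we use \eqref{q3} with $n-1$ derivatives.

The function $\hat\rho-\rho-\beta\varphi$ vanishes in the incompressible case. In the compressible case it is $(\hat\rho-\rho)^2$ times a smooth function of $(\rho,\hat\rho)$. The first integral in \eqref{Q} is therefore $O(\eps^{n-4}\eps^{3(n-1)})=O(\eps^{4n-7})$.

In the second integral, Taylor's formula, \eqref{q2} and \eqref{small} give
\begin{align*}
\hat\rho\,\nabla_\xi\psi[\hat v]-\rho\,\nabla_\xi\psi[v]={}&(\hat\rho-\rho)\nabla_\xi\psi[v]+\hat\rho\sum_{1\leq|\nu|\leq6}\frac{(\hat v-v)^\nu}{\nu!}\,\partial^\nu_\xi\nabla_\xi\psi[v]\\
&+O\bigl(\eps^{-24}\eps^{7(n-4)}\bigr).
\end{align*}
We multiply by $\nabla\varphi$ and integrate. The first term contributes $O(\eps^{n-4}\eps^{3(n-1)-3})=O(\eps^{4n-10})$. A term with $|\nu|=j\geq1$ contributes
\[
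O\bigl(\eps^{(n-4)j}\,\eps^{3(n-1)-3(j+1)}\bigr)=O\bigl(\eps^{3n-6+(n-7)j}\bigr)=O(\eps^{4n-13}).
\]
The remainder is also $O(\eps^{4n-13})$, since $n\geq13$. Altogether,
\[
|\mathcal Q|\lesssim\eps^{4n-13}\leq\eps^{3s+7}=\eps^{K+6}.
\]
This contradicts \eqref{lower}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The set in question is $\bigcup_N\mathcal E_N$. Each $\mathcal E_N$ is nowhere dense by Proposition \ref{prop:interior}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
(a) For integers $N\geq1/T$, let $\mathcal L_N\subset\mathfrak Y$ be the set of data for which the linearized equation has a solution with $\norm{d}{L^\infty(0,1/N;H^5)}\leq N$. This set is convex and symmetric, and it is closed by the compactness argument used above. It suffices to show that it has empty interior.

Otherwise $\mathcal L_N$ is a neighborhood of zero, so it contains all elements of $\mathfrak Y$ of sufficiently small $H^s$ norm, for some $s$. Apply Proposition \ref{prop:quasi} on $[0,1/N]$ with $M=3s+4$. By linearity, the datum $(0,P_\eps)$ has a solution $d$ with $\norm{d}{L^\infty(0,1/N;H^5)}\lesssim\eps^{-3s}$. For fixed $\eps$, we use \eqref{dual} with $\hat u=u+\delta d$. Here $\mathcal R(u)=0$, while $\mathcal R(\hat u)$ and $\mathcal Q$ are $O(\delta^2)$. Dividing by $\delta$ and letting $\delta\to0$, we obtain
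\[
\int_\Omega\rho_0P_\eps\cdot\nabla_\xi\psi[v_0]\,dx\,d\mu=\iint\bigl(\Phi'(u)d\bigr)(\beta G-\K G)=O(\eps^{M-3s})=O(\eps^4).
\]
This contradicts \eqref{q4}.

(b) Since $\theta>\frac12$, there is an integer $K\geq\max\{10,3s+1\}$ with
\[
2\theta(K-3s)-6>K+3 .
\]
Take the data \eqref{data}, and suppose that the quotient in the theorem is bounded along a subsequence. Then $\norm{u^\eps-u}{L^\infty(0,T;H^2)}\lesssim\eps^{\theta(K-3s)}$, which tends to zero. In particular, \eqref{lower} applies. On the other hand, \eqref{Q}, \eqref{q2} and Lemma \ref{lem:F} give
\[
|\mathcal Q|\lesssim\eps^{-6}\norm{u^\eps-u}{L^\infty(0,T;H^2)}^2\lesssim\eps^{2\theta(K-3s)-6},
\]
which contradicts \eqref{lower}.
\end{proof}

\section{A consequence for the hydrostatic limit}\label{sec:limit}

The incompressible case of \eqref{PE} is the formal limit of the Euler equations in a layer of aspect ratio $\delta\to0$. In rescaled variables, these read
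\begin{equation}\label{euler}
\begin{cases}
\dt v+v\cdot\nabla v+w\dz v+fv^\perp+\nabla P=0 & \text{in }\Omega,\\
\delta^2(\dt w+v\cdot\nabla w+w\dz w)+\dz P=0 & \text{in }\Omega,\\
\dv v+\dz w=0 & \text{in }\Omega,
\end{cases}
\end{equation}
with $w=0$ at $z=0,1$. In two dimensions, the limit is justified under the local Rayleigh condition \cite{Gr,MW}. In three dimensions, uniform Sobolev bounds fail for generic data.

\begin{corollary}
Let $s,n$ be as in Theorem \ref{thm:1}, and let $(1,v_0)\in\X^s$ lie outside the meagre set of that theorem for the incompressible case. Then, for every $T>0$, there is no sequence of solutions of \eqref{euler} with $\delta\to0$ such that $v^\delta(0)\to v_0$ in $L^2$ and $v^\delta$ is bounded in $L^\infty(0,T;H^n)$.
\end{corollary}
\begin{proof}
Suppose that there is such a sequence. Then $w^\delta=-\int_0^z\dv v^\delta$ is bounded in $L^\infty(0,T;H^{n-1})$. Eliminating $P$ from the first two equations shows that $\dt(\dz v^\delta-\delta^2\nabla w^\delta)$ is bounded in $L^\infty(0,T;L^2)$. Since $\dv\overline{v^\delta}=0$, applying the Leray projection on $\T^2$ to the averaged first equation gives the same bound for $\dt\overline{v^\delta}$.

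Hence a subsequence of $v^\delta$ converges in $C([0,T];L^2)$, and by interpolation in $C([0,T];H^{n-1})$, to some $v\in L^\infty(0,T;H^n)$ with $v(0)=v_0$ and $\dv\overline v=0$. In the limit, $\dt v+v\cdot\nabla v+w\dz v+fv^\perp$ is independent of $z$, and its vertical average is a gradient $-\nabla\Phi$. Taking the divergence gives \eqref{pressure}. Thus $(1,v)$ is an $H^n$ solution of \eqref{PE}, contrary to the choice of $v_0$.
\end{proof}

\end{document}
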